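\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{q}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\newtheorem{claim}[thm]{Claim}
\newtheorem{notation}[thm]{Notation}
\newtheorem{awlog}[thm]{Additional Assumption}
\numberwithin{equation}{thm}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\newcommand{\dbar}{\bar\partial}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

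\title[Differential forms on log canonical spaces via Stokes' theorem]{Extending differential forms on log canonical spaces by Stokes' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a short proof of the extension theorem of Greb, Kebekus,
Kov\'acs and Peternell for differential forms on log canonical pairs, in its
full strength. The proof uses resolution of singularities and one integration
by parts. It needs no Hodge theory, no vanishing theorem and no minimal model
program. Regular extension over the klt locus and logarithmic extension over
its complement come from the same inequality, applied with two different
weights.

The argument also yields the theorem of Kebekus and Schnell for algebraic
varieties with rational singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

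Let $X$ be a normal complex variety of dimension $n$, and let
$\pi:\wt X\to X$ be a resolution. A $p$-form on the smooth locus of $X$ can be
read as a rational form on $\wt X$. To study it with the tools of smooth
geometry, one has to control its poles along the exceptional divisors.

\subsubsection*{The case of top degree}

For $p=n$, these poles are bounded by discrepancies. An $n$-form acquires no
poles if $X$ is Kawamata log terminal (klt), and at most simple poles if $X$
is log canonical (lc). The definitions of these singularities say nothing
about other degrees.

\begin{q}\label{q:1}
Why does a bound for the poles of $n$-forms imply a bound for the poles of
$p$-forms, for every $p$?
\end{q}

We answer Question~\ref{q:1} by an elementary integral inequality.

\subsection{Main results}

Our aim is a new proof of the following theorem, which is
\cite[Thm.~1.5]{GKKP11}.

\begin{thm}[Extension Theorem of Greb--Kebekus--Kov\'acs--Peternell]\label{thm:main}
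Consider a complex quasi-projective lc pair $(X,D)$ and a log resolution
$\pi:\wt X\to X$. Write $W\subset X$ for the complement of the largest open
set on which $(X,D)$ is klt, and $\wt D$ for the sum of all prime divisors of
$\wt X$ that map into $W$. Then $\pi_*\Omega^p_{\wt X}(\log\wt D)$ is
reflexive for every $0\le p\le\dim X$. More precisely,
$$
\pi_*\Omega^p_{\wt X}(\log\wt D)=\Omega^{[p]}_X(\log\rd D).
$$
\end{thm}

For a klt pair one has $\wt D=0$, so that all forms extend without poles. This
is \cite[Thm.~1.4]{GKKP11}.

Theorem~\ref{thm:main} will follow at once from the case of top degree and
from the next statement. For $J=\{j_1<\dots<j_s\}$, we write
$dx_J=dx_{j_1}\wedge\dots\wedge dx_{j_s}$.

\begin{thm}[Extension Criterion]\label{thm:crit}
Let $X\subseteq\C^N$ be a closed subvariety of dimension $n$, with coordinate
functions $x_1,\dots,x_N$. Let $\sigma$ be a rational $p$-form on $X$, and let
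$c\in\{0,1\}$. Assume that the $n$-forms
$$
\sigma\wedge dx_J\quad(|J|=n-p)\qquad\text{and}\qquad
d\sigma\wedge dx_J\quad(|J|=n-p-1)
$$
have pole order at most $c$ along every divisor over $X$. Then $\sigma$ and
$d\sigma$ have pole order at most $c$ along every divisor over $X$.
\end{thm}

This criterion is due to Kebekus and Schnell. Theorem~\ref{thm:crit} is an
algebraic version of \cite[Thms.~1.1 and 1.2]{KS21}, formulated so that
$\sigma$ may also have poles along divisors of $X$. Our contribution is the
proof. It rests on Hironaka's principalisation theorem, Stokes' theorem and
the completion of a square. None of the results discussed in the next
subsection is used.

\subsection{Previous results}

Forms of small degree were treated by van~Straten and Steenbrink \cite{SS85}
and by Flenner \cite{Fle88}. The degrees $1$, $n-1$ and $n$ on reduced lc
pairs were treated in \cite{GKK10}.

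The original proof of Theorem~\ref{thm:main} in \cite{GKKP11} has two stages.
Logarithmic extension is derived from Steenbrink's vanishing theorem and from
the Du~Bois property of lc singularities. The superfluous poles are then
removed by running a minimal model program, using rational chain connectedness
of fibres and a theory of residues on dlt pairs. Graf \cite{Gra21} later gave
another proof of logarithmic extension, based on the minimal model program. He
also found a short proof of a logarithmic version of Flenner's theorem
\cite{Gra19}.

Kebekus and Schnell \cite{KS21} proved their criterion for all reduced complex
spaces of pure dimension, by means of the Decomposition Theorem and Saito's
mixed Hodge modules. Their work was extended to Du~Bois singularities by Park
\cite{Par23} and Tighe \cite{Tig23}, and Park recovers Theorem~\ref{thm:main}
in this way. For analogues and counterexamples in positive characteristic, see
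Kawakami \cite{Kaw26}. Kebekus and Schnell ask in \cite[Sect.~1.2]{KS21} for
an analytic proof of their criterion, and suggest $L^2$-Hodge theory. The
proof below is analytic, although it solves no $\dbar$-equation and uses no
harmonic forms.

The analytic techniques have well-known sources. Estimating a product of
$(1,1)$-forms one factor at a time is the method of Chern, Levine and
Nirenberg \cite{CLN69}. Together with the Cauchy--Schwarz inequality, it is
used to extend positive currents across pluripolar sets, see \cite{DEE03} and
\cite[Sect.~2]{DS07}. Absorbing a cross term into the gradient of a weight
goes back to Hardy's inequality and, in complex analysis, to Donnelly and
Fefferman \cite{DF83}. Demailly \cite{Dem02} applied a closely related
integration by parts to twisted holomorphic $p$-forms on compact K\"ahler
manifolds. We know of no earlier proof of Theorem~\ref{thm:main} or
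Theorem~\ref{thm:crit} by such methods.

\subsection{Outline of the paper}

Section~\ref{sec:notation} fixes notation and settles the case of top degree.
Section~\ref{sec:appl} contains an example and the application to rational
singularities, neither of which is needed later. The integral inequality is
established in Section~\ref{sec:hardy}. Theorems~\ref{thm:crit} and
\ref{thm:main} are proven in Sections~\ref{sec:crit} and \ref{sec:main}.

\section{Notation and standard facts}\label{sec:notation}

\subsection{Resolutions and poles}

Varieties are irreducible, reduced and defined over $\C$. A \emph{resolution}
of $X$ is a proper birational morphism $X'\to X$ with $X'$ smooth. A
\emph{divisor over $X$} is a prime divisor $F$ on some resolution $X'$.
Functions and rational forms on $X$ keep their names when pulled back to $X'$.

A rational $p$-form $\sigma$ has \emph{pole order at most $c$} along $F$ if
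$z^c\sigma$ is a regular section of $\Omega^p_{X'}$ near a general point of
$F$, where $z$ is a local equation of $F$. A resolution of $X'$ is isomorphic
over the general point of $F$. The condition is therefore unchanged when $F$
is replaced by its strict transform.

\begin{fact}[{Principalisation, \cite{Hir64}, \cite[Chapt.~3]{Kol07}}]\label{fact:hironaka}
If $X'$ is a smooth variety and $\mathcal I\subseteq\sO_{X'}$ a non-zero
coherent ideal, then there exists a resolution $Y\to X'$ such that
$\mathcal I\cdot\sO_Y$ is the ideal of an effective divisor with simple normal
crossing (snc) support.
\end{fact}

\subsection{Pairs and logarithmic forms}\label{ssec:pairs}

We follow \cite{KM98}. A \emph{pair} $(X,D)$ consists of a normal variety and
a $\Q$-divisor with coefficients in $[0,1]$ such that $K_X+D$ is $\Q$-Cartier.
A \emph{log resolution} is a resolution whose exceptional set is a divisor
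that, together with the preimage of $\supp D$, forms an snc divisor.

If $F$ is a prime divisor on a resolution $\rho:X'\to X$, and $\eta\neq0$ is a
rational form of top degree, then the \emph{discrepancy} $a(F,X,D)$ is the
coefficient of $F$ in
$$
\divi_{X'}(\eta)-\rho^*\bigl(\divi_X(\eta)+D\bigr).
$$
It does not depend on $\eta$. The pair is \emph{lc} if $a(F,X,D)\ge-1$ for all
divisors $F$ over $X$, exceptional or not. It is \emph{klt} if all these
inequalities are strict.

Let $\Delta$ be a reduced snc divisor on a smooth variety $Y$. A rational form
$\sigma$ is a section of $\Omega^p_Y(\log\Delta)$ if and only if $\sigma$ and
$d\sigma$ have at most simple poles along the components of $\Delta$, and no
poles along any other prime divisor, cf.~\cite[Sect.~2]{EV92}. For a pair
$(X,D)$, the reflexive sheaf $\Omega^{[p]}_X(\log\rd D)$ is the push-forward
of $\Omega^p(\log\rd D)$ from the open set where $X$ is smooth and $\rd D$ is
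snc. The complement of that set has codimension at least two. Sections are
thus described by the same condition along the prime divisors of $X$.

\begin{lem}[Forms of top degree]\label{lem:top}
Let $(X,D)$ be an lc pair of dimension $n$, let $\eta$ be a section of
$\Omega^{[n]}_X(\log\rd D)$, and let $F$ be a divisor over $X$. Then $\eta$
has at most a simple pole along $F$. If $(X,D)$ is klt, it has no pole along
$F$.
\end{lem}

\begin{proof}
Assume that $\eta\ne0$. The $\Q$-Cartier divisor $\divi_X(\eta)+D$ is
effective, and so is its pull-back to any resolution. The integer
$\ord_F\eta$ is therefore at least $a(F,X,D)$.
\end{proof}

\subsection{Positive forms}

\begin{notation}\label{not:bracket}
For forms $\alpha,\beta$ of type $(q,0)$ on a complex manifold, set
$$
\langle\alpha,\beta\rangle:=i^{q^2}\,\alpha\wedge\overline\beta
\qquad\text{and}\qquad|\alpha|^2:=\langle\alpha,\alpha\rangle .
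$$
These are forms of type $(q,q)$, and no metric is involved. One has
\begin{equation}\label{eq:mult}
\overline{\langle\alpha,\beta\rangle}=\langle\beta,\alpha\rangle
\qquad\text{and}\qquad
|\alpha\wedge\alpha'|^2=|\alpha|^2\wedge|\alpha'|^2
\end{equation}
for every form $\alpha'$ of type $(q',0)$.
\end{notation}

\begin{lem}[Positivity]\label{lem:pos}
On a complex manifold of dimension $n$, let $S$ be a product of $n-q$
semipositive $(1,1)$-forms. At every point,
$\langle\alpha,\beta\rangle\wedge S$ is then a positive semidefinite Hermitian
form in the $(q,0)$-forms $\alpha,\beta$. Moreover, $|\alpha|^2\wedge S$ does
not decrease when a semipositive form is added to one of the factors of $S$.
\end{lem}

\begin{proof}
At a given point, each factor of $S$ is a sum of terms $|\lambda|^2$ with
$\lambda$ of type $(1,0)$. By \eqref{eq:mult}, the form $|\alpha|^2\wedge S$
is a sum of terms $|\eta|^2$ with $\eta$ of type $(n,0)$, and these are
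non-negative. The last assertion follows by linearity in each factor.
\end{proof}

\section{An example and an application}\label{sec:appl}

The assumption on $d\sigma$ in Theorem~\ref{thm:crit} is needed even if one
only wants to bound the poles of $\sigma$.

\begin{ex}
Let $X\subset\C^2$ be the cuspidal curve $(x_1,x_2)=(t^2,t^3)$, and let
$\sigma$ be the function $1/t$. The forms $\sigma\,dx_1=2\,dt$ and
$\sigma\,dx_2=3t\,dt$ are regular on the normalisation, but $\sigma$ is not.
\end{ex}

The Extension Criterion also gives the algebraic case of the following result
of \cite{KS21}.

\begin{cor}[Extension on varieties with rational singularities]
Let $\pi:\wt X\to X$ be a resolution of a normal variety of dimension $n$.
Assume that $\pi_*\Omega^n_{\wt X}$ is reflexive, as is the case if $X$ has
rational singularities. Then $\pi_*\Omega^p_{\wt X}$ is reflexive for all $p$.
\end{cor}

\begin{proof}
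It suffices to show, for affine $X$, that every $p$-form $\sigma$ on the
smooth locus is regular on $\wt X$. The $n$-forms $\sigma\wedge dx_J$ and
$d\sigma\wedge dx_J$ are regular on $\wt X$ by assumption. Since any two
resolutions are dominated by a third, they have no pole along any divisor over
$X$. Apply Theorem~\ref{thm:crit} with $c=0$.
\end{proof}

\section{A Hardy-type inequality for holomorphic forms}\label{sec:hardy}

\subsection{Main result of this section}

We work in the following situation.

\begin{setup}\label{setup:hardy}
Let $M$ be a complex manifold of dimension $n$. Let $\varphi,\chi:M\to\R$ and
$g:\R\to(0,\infty)$ be smooth functions with the following properties.
\begin{enumerate}
\item The form $\theta:=i\partial\dbar\varphi$ is semipositive.
\item For every $t\in\R$, the set $\supp\chi\cap\{\varphi\ge t\}$ is compact.
\item We have $g'>0$, and $g(t)\to0$ as $t\to-\infty$.
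\end{enumerate}
Set $w:=g^2/g'$.
\end{setup}

\begin{prop}[Hardy-type inequality]\label{prop:hardy}
In Setup~\ref{setup:hardy}, let $\tau$ be a holomorphic $q$-form on $M$, where
$q<n$. Let $S$ be a product of $n-q-1$ smooth, closed, semipositive
$(1,1)$-forms. Then
\begin{equation}\label{eq:hardy}
\int_M g(\varphi)\,\chi^2\,|\tau|^2\wedge\theta\wedge S\;\le\;
\int_M w(\varphi)\,\bigl|\partial\chi\wedge\tau+\tfrac12\chi\,d\tau\bigr|^2\wedge S .
\end{equation}
\end{prop}

Both integrands are non-negative by Lemma~\ref{lem:pos}, and the integrals are
allowed to be infinite. No assumption is made on the growth of $\tau$ as
$\varphi\to-\infty$.

\subsection{Proof of Proposition~\ref*{prop:hardy}}

Let $t$ be a regular value of $\varphi$, so that $M_t:=\{\varphi\ge t\}$ is a
manifold with boundary. Set
$$
u:=g(\varphi)-g(t),\qquad
\alpha:=\chi\,\partial\varphi\wedge\tau,\qquad
\beta:=\partial\chi\wedge\tau+\tfrac12\chi\,d\tau,
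$$
and consider the form
$$
\Xi:=i^{(q+1)^2}\,(u\chi^2\tau)\wedge\dbar\varphi\wedge\overline\tau\wedge S .
$$
It has type $(n-1,n)$, so that $d\Xi=\partial\Xi$. We have
$\partial\overline\tau=0$, $\partial S=0$ and
$$
\partial(u\chi^2\tau)=\chi\cdot\bigl(g'(\varphi)\,\alpha+2u\,\beta\bigr).
$$
Since $(-1)^q\,i^{(q+1)^2}=i\cdot i^{q^2}$, the Leibniz rule gives
\begin{equation}\label{eq:dXi}
d\Xi=\Bigl(g'(\varphi)\,|\alpha|^2+2u\,\langle\beta,\alpha\rangle
+u\chi^2\,|\tau|^2\wedge\theta\Bigr)\wedge S .
\end{equation}
Take real parts in \eqref{eq:dXi} and complete the square:
\begin{equation}\label{eq:square}
\operatorname{Re}d\Xi=\Bigl(g'(\varphi)\,\Bigl|\alpha+\frac{u}{g'(\varphi)}\,\beta\Bigr|^2
-\frac{u^2}{g'(\varphi)}\,|\beta|^2+u\chi^2\,|\tau|^2\wedge\theta\Bigr)\wedge S .
\end{equation}

The form $\Xi$ has compact support in $M_t$. It vanishes on the boundary
because $u$ does. Stokes' theorem therefore gives $\int_{M_t}d\Xi=0$. The
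first term of \eqref{eq:square} is non-negative by Lemma~\ref{lem:pos}, and
$0\le u\le g(\varphi)$ on $M_t$. Hence
$$
\int_{M_t}\bigl(g(\varphi)-g(t)\bigr)\,\chi^2\,|\tau|^2\wedge\theta\wedge S
\;\le\;\int_{M_t}\frac{u^2}{g'(\varphi)}\,|\beta|^2\wedge S
\;\le\;\int_M w(\varphi)\,|\beta|^2\wedge S .
$$
By Sard's theorem we may let $t$ decrease to $-\infty$ through regular values.
Then $g(t)$ decreases to $0$, and \eqref{eq:hardy} follows by monotone
convergence. \qed

\section{Proof of the Extension Criterion~\ref*{thm:crit}}\label{sec:crit}

We keep the notation of Theorem~\ref{thm:crit} and fix a prime divisor $F$ on
a resolution $X'\to X$. Throughout this section, $\tau$ stands for either of
the forms $\sigma$ and $d\sigma$, and $q$ for its degree. We need to bound the
pole order of $\tau$ along $F$, and only the case $q\le n$ has content.

\subsection{Idea of proof}

The assumption controls the products of $\tau$ with the differentials $dx_j$,
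but these need not span the cotangent space along $F$. We would like to
control its products with the differentials of local coordinates
$y_1,\dots,y_n$ at a general point of $F$. Proposition~\ref{prop:hardy} allows
us to trade the $dx_j$ for the $dy_j$, one at a time.

Each trade replaces the weight $w(\varphi)$ by $g(\varphi)$, which may be much
smaller. However, pole orders are integers. For suitable $g$, square
integrability of a meromorphic $n$-form against either weight just means that
its pole order is at most $c$. Nothing is lost, and the trade can be repeated.

\subsection{Setup of notation}

Choose rational functions $y_1,\dots,y_n$ that are local coordinates at a
general point of $F$. Write $y_j=f_j/f_0$ with regular functions
$f_0,\dots,f_n$ on the affine variety $X$. Multiplying all $f_j$ by a suitable
non-zero regular function, we may assume the following.

\begin{awlog}\label{awlog:reg}
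Away from the common zeros of $f_0,\dots,f_n$, the variety $X$ is smooth and
the form $\sigma$ is regular.
\end{awlog}

Apply Fact~\ref{fact:hironaka} to the ideal generated by the $f_j$ on $X'$. We
obtain a resolution $\rho:Y\to X$ on which the $f_j$ generate the ideal of a
divisor $\sum m_aE_a$, where $m_a\ge1$ and $E:=\sum E_a$ is snc. Replace $F$
by its strict transform in $Y$. The forms $\sigma$ and $d\sigma$ are
holomorphic on $M:=Y\setminus E$. On $M$, set
$$
\varphi:=\log\sum_{j=0}^n|f_j|^2,\qquad
\theta:=i\partial\dbar\varphi,\qquad
\omega:=\sum_{j=1}^N|dx_j|^2 .
$$

Near any point of $Y$, and after renumbering the $E_a$, there are holomorphic
coordinates $z_1,\dots,z_n$ such that $E=\{z_1\cdots z_r=0\}$ and
$f_j=z_1^{m_1}\cdots z_r^{m_r}h_j$, with holomorphic functions $h_j$ that have
no common zero. In these coordinates,
\begin{equation}\label{eq:phi}
\varphi=\sum_{a=1}^r m_a\log|z_a|^2+(\text{smooth function}).
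\end{equation}
It also follows that $\gamma:=[f_0:\dots:f_n]$ is a morphism $Y\to\bP^n$, and
that $\theta$ is the pull-back of the Fubini--Study form by $\gamma$. Both
$\theta$ and $\omega$ thus extend to smooth, closed, semipositive
$(1,1)$-forms on $Y$.

If $V\subseteq Y$ is open in the analytic topology, we call a non-negative
$(n,n)$-form on $V\setminus E$ \emph{locally integrable on $V$} if its
integral over $K\setminus E$ is finite for every compact set $K\subset V$.

\subsection{Choice of the weight}

This is the only step where the cases $c=0$ and $c=1$ differ.
\begin{itemize}[leftmargin=*]
\item If $c=0$, let $g:\R\to(0,\infty)$ be any smooth function with $g'>0$ and
with $g(t)=-1/t$ for $t\le-1$. Then $w=g^2/g'$ satisfies $w(t)=1$ for
$t\le-1$.
\item If $c=1$, choose $\varepsilon>0$ such that $\varepsilon m_a\le1$ for all
$a$, and let $g(t):=e^{\varepsilon t}$. Then $w=g^2/g'=g/\varepsilon$.
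\end{itemize}

\begin{claim}[Both weights detect poles]\label{claim:weights}
Let $V\subseteq Y$ be open in the analytic topology, and let $\eta$ be a
meromorphic $n$-form on $V$, holomorphic away from $E$. The following are
equivalent.
\begin{enumerate}
\item The form $\eta$ has pole order at most $c$ along all components of
$E\cap V$.
\item The form $w(\varphi)\,|\eta|^2$ is locally integrable on $V$.
\item The form $g(\varphi)\,|\eta|^2$ is locally integrable on $V$.
\end{enumerate}
\end{claim}

\begin{proof}
We use the coordinates of \eqref{eq:phi} and identify $(n,n)$-forms with their
densities.

Assume (a). If $c=0$, then $w(\varphi)|\eta|^2$ is locally bounded. If $c=1$,
it is locally bounded by a multiple of
$\prod_{a\le r}|z_a|^{2\varepsilon m_a-2}$, which is integrable. This gives
(b).

Condition (b) implies (c) because $g/w$ is bounded on every half-line
$(-\infty,t]$, and $\varphi$ is locally bounded from above on $Y$.

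Finally, assume that (a) fails along some component of $E\cap V$. Near a
general point of that component we have $E=\{z_1=0\}$, and $|\eta|^2$ is
bounded from below by a positive multiple of $|z_1|^{-2c-2}$. Likewise,
$g(\varphi)$ is bounded from below by a positive multiple of
$1/\bigl|\log|z_1|\bigr|$ if $c=0$, and of $|z_1|^2$ if $c=1$. In both cases,
$g(\varphi)|\eta|^2$ dominates a positive multiple of
$$
\frac{1}{|z_1|^2\,\bigl|\log|z_1|\bigr|}.
$$
Since $\int_0^\delta\frac{ds}{s\,|\log s|}=\infty$ for all $0<\delta<1$,
condition (c) fails.
\end{proof}

\subsection{The mixed volume forms}

\begin{notation}\label{not:mu}
For $0\le k\le n-q$, consider the non-negative $(n,n)$-form
$$
\mu_k(\tau):=|\tau|^2\wedge\theta^k\wedge\omega^{n-q-k}
$$
on $M$.
\end{notation}

Given a point of $Y$, choose a standard affine chart of $\bP^n$ that contains
its image under $\gamma$. Let $v_1,\dots,v_n$ be the pull-backs of the affine
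coordinates. On a small neighbourhood of the point, $\theta$ lies between two
positive constant multiples of $\sum|dv_j|^2$, because the Fubini--Study and
Euclidean metrics are locally comparable. By Lemma~\ref{lem:pos} and
\eqref{eq:mult}, the form $\mu_k(\tau)$ therefore lies between two positive
constant multiples of
\begin{equation}\label{eq:sum}
\sum_{|I|=k,\ |J|=n-q-k}|\tau\wedge dv_I\wedge dx_J|^2 .
\end{equation}
Applying Claim~\ref{claim:weights} to each summand of \eqref{eq:sum}, we
obtain the following.

\begin{claim}\label{claim:noloss}
The form $g(\varphi)\mu_k(\tau)$ is locally integrable on $Y$ if and only if
$w(\varphi)\mu_k(\tau)$ is. \qed
\end{claim}

\subsection{The induction}

\begin{claim}\label{claim:ind}
For both choices of $\tau$ and for all $0\le k\le n-q$, the form
$w(\varphi)\mu_k(\tau)$ is locally integrable on $Y$.
\end{claim}

We argue by induction on $k$, treating $\sigma$ and $d\sigma$ together.

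\subsubsection*{Proof of Claim~\ref*{claim:ind}, start of induction}

For $k=0$, the $n$-forms that appear in \eqref{eq:sum} are the
$\tau\wedge dx_J$. By the assumption of Theorem~\ref{thm:crit}, they have pole
order at most $c$ along every component of $E$. Claim~\ref{claim:weights}
gives the assertion.

\subsubsection*{Proof of Claim~\ref*{claim:ind}, inductive step}

Assume the claim for $k$, and let $k+1\le n-q$. Given a compact set
$K\subset Y$, choose a smooth function $\chi_0:\C^N\to[0,1]$ with compact
support that equals $1$ on $\rho(K)$. Set $\chi:=\chi_0\circ\rho$. Since
$Y\to\C^N$ is proper, $L:=\supp\chi\subseteq Y$ is compact. For every $t$, the
set
$$
L\cap\{\varphi\ge t\}=L\cap\Bigl\{\sum|f_j|^2\ge e^t\Bigr\}
$$
is then a compact subset of $M$, so that we are in Setup~\ref{setup:hardy}.

There is a constant $C$ with $|\partial\chi|^2\le C\omega$, because such an
inequality holds for $\chi_0$ on $\C^N$. Set
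$S:=\theta^k\wedge\omega^{n-q-k-1}$. Lemma~\ref{lem:pos} gives
\begin{align*}
\bigl|\partial\chi\wedge\tau+\tfrac12\chi\,d\tau\bigr|^2\wedge S
&\le 2\,|\tau|^2\wedge|\partial\chi|^2\wedge S+\tfrac12\,|d\tau|^2\wedge S\\
&\le 2C\,\mu_k(\tau)+\tfrac12\,\mu_k(d\tau),
\end{align*}
where the last term is zero if $\tau=d\sigma$. The left-hand side vanishes
outside $L$. As $|\tau|^2\wedge\theta\wedge S=\mu_{k+1}(\tau)$,
Proposition~\ref{prop:hardy} yields
$$
\int_{K\setminus E}g(\varphi)\,\mu_{k+1}(\tau)\;\le\;
2C\int_{L\setminus E}w(\varphi)\,\mu_k(\tau)
+\frac12\int_{L\setminus E}w(\varphi)\,\mu_k(d\tau).
$$
The form $d\tau$ is either $d\sigma$ or zero, and its degree is at most $n-k$.
Both integrals on the right are thus finite by the induction hypothesis. Hence
$g(\varphi)\mu_{k+1}(\tau)$ is locally integrable on $Y$. By
Claim~\ref{claim:noloss}, so is $w(\varphi)\mu_{k+1}(\tau)$. \qed

\subsection{Completion of the proof}

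Near a general point of $F$ we have $\gamma=[1:y_1:\dots:y_n]$, and we may
take $v_j=y_j$ in \eqref{eq:sum}. Claim~\ref{claim:ind} for $k=n-q$ and
Claim~\ref{claim:weights} show that the $n$-forms
$$
\tau\wedge dy_I,\qquad|I|=n-q,
$$
have pole order at most $c$ along $F$. The $y_j$ are local coordinates at this
point. Up to sign, the coefficients of these $n$-forms are exactly the
coefficients of $\tau$. It follows that $\tau$ has pole order at most $c$
along $F$, and Theorem~\ref{thm:crit} is shown. \qed

\section{Proof of the Extension Theorem~\ref*{thm:main}}\label{sec:main}

We keep the notation of Theorem~\ref{thm:main} and write $n:=\dim X$.

\subsection{Reduction to a bound on poles}

At a general point of a prime divisor $P\subset X$, both $X$ and $P$ are
smooth, and $D$ is a multiple of $P$. Hence $P$ is contained in $W$ if and
only if it is a component of $\rd D$. The divisor $\wt D$ therefore consists
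of the strict transform of $\rd D$ and of some exceptional divisors. In
particular, it is snc. Since $\pi$ is isomorphic over the general point of
every prime divisor of $X$, we obtain an inclusion
$$
\pi_*\Omega^p_{\wt X}(\log\wt D)\subseteq\Omega^{[p]}_X(\log\rd D)
$$
of sheaves of rational forms.

For the opposite inclusion, let $U\subseteq X$ be a non-empty open set, and
let $\sigma$ be a section of $\Omega^{[p]}_X(\log\rd D)$ over $U$. By the
description of logarithmic forms in Section~\ref{ssec:pairs}, it suffices to
prove the following.

\begin{claim}\label{claim:final}
Let $F\subset\wt X$ be a prime divisor that meets $\pi^{-1}(U)$. Set $c:=1$ if
$F$ is a component of $\wt D$, and $c:=0$ otherwise. Then $\sigma$ and
$d\sigma$ have pole order at most $c$ along $F$.
\end{claim}

\subsection{Proof of Claim~\ref*{claim:final}}

Choose an affine open set $U'\subseteq U$ that meets $\pi(F)$. If $c=0$, then
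$\pi(F)\not\subseteq W$, and we choose $U'$ disjoint from $W$. The pair
$(U',D|_{U'})$ is then lc, and it is klt if $c=0$. The set
$F\cap\pi^{-1}(U')$ is a divisor over $U'$.

Embed $U'$ as a closed subvariety of some $\C^N$. Along the prime divisors of
$U'$, the forms $\sigma$ and $d\sigma$ have at most simple poles, and these
lie on $\rd D$. Since the $dx_J$ are regular, the $n$-forms
$\sigma\wedge dx_J$ and $d\sigma\wedge dx_J$ are sections of
$\Omega^{[n]}_X(\log\rd D)$ over $U'$. By Lemma~\ref{lem:top}, they have pole
order at most $c$ along every divisor over $U'$. Theorem~\ref{thm:crit} now
gives Claim~\ref{claim:final}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
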